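# The third homology of the Monster, the Baby Monster and the Fischer groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that H⁴(𝕄;ℤ) is cyclic of order 24, generated by the anomaly of the moonshine module, as conjectured by Johnson-Freyd. We also determine the third homology of the Baby Monster, of the three Fischer groups, and of all their covering groups. The third homology of the Monster is generated by a spherical space form, and its 196883-dimensional representation is spin but not string.

## 1. Introduction

For a finite group G, the group H⁴(G;ℤ) ≅ H³(G;U(1)) is Pontryagin dual to H₃(G). It is where the anomaly of a G-action on a holomorphic conformal field theory lives. The basic example is the anomaly ω ∈ H⁴(𝕄;ℤ) of the Monster acting on the moonshine module.

**Previous results.** Johnson-Freyd [JF] proved that ω has order 24. He conjectured that ω generates H⁴(𝕄;ℤ), and that c₂ vanishes for every representation of 𝕄 [JF, Conjectures 2 and 3]. The best results known to me are those of Johnson-Freyd and Treumann [JT2].

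- They show that H⁴(𝕄;ℤ) ≅ ℤ/24 ⊕ X, with |X| dividing 4.
- They compute H⁴ for Fi₂₂ and 3.Fi₂₂, and for Fi₂₃ away from the prime 3.
- They show that the 2-parts for 2.Fi₂₂ and Fi′₂₄ have order 2 or 4.

They leave open the 3-parts for Fi₂₃, Fi′₂₄ and 3.Fi′₂₄, and give no result for the Baby Monster 𝔹 or its double cover. We settle all of these cases.

**Theorem A.**

1. H⁴(𝕄;ℤ) ≅ ℤ/24, generated by ω.
2. For the subgroups G = 2.𝔹, 3.Fi′₂₄, Fi₂₃ and 2.Fi₂₂ of 𝕄, the group H⁴(G;ℤ) is generated by the restriction of ω. Equivalently, H₃(G) → H₃(𝕄) is injective.
3. The group H₃(G) is cyclic of the following order.

| G | 𝕄 | 𝔹 | 2.𝔹 | Fi′₂₄ | 3.Fi′₂₄ | Fi₂₃ | 2.Fi₂₂ | 6.Fi₂₂ |
|---|---|---|---|---|---|---|---|---|
| order | 24 | 4 | 8 | 2 | 6 | 2 | 2 | 6 |

**Theorem B.**

1. The Monster has a subgroup Γ ≅ Q₁₆ × ℤ/3 such that the fundamental class of the space form S³/Γ maps to a generator of H₃(𝕄).
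2. Every complex representation of 𝕄 has c₂ = 0.
3. The real representation of dimension 196883 has p₁/2 = 12ω ≠ 0.

The proofs use the published results listed in §2.2, several of which were obtained by machine. No new machine calculation is needed. We do not treat Ru, HN or Th, the remaining open cases in the table of [JT2].

## 2. Preliminaries

### 2.1. Conventions

Write Hⁿ(G) = Hⁿ(G;ℤ), and use a subscript (p) for p-primary parts. Restriction to a subgroup of index prime to p is injective on p-parts. Names of groups and conjugacy classes follow [ATLAS], which is also our source for unreferenced facts about them.

For A normal in G, put E^{ij} = Hⁱ(G/A; Hʲ(A)). The Lyndon–Hochschild–Serre spectral sequence gives a filtration H⁴(G) ⊇ F¹ ⊇ F² ⊇ F⁴. Here F¹ is the kernel of restriction to A, and F⁴ is the image of inflation from G/A. There are injections

$$H^4(G)/F^1\hookrightarrow E^{04},\qquad F^1/F^2\hookrightarrow E^{13},\qquad F^2/F^4\hookrightarrow E^{22}/d_2E^{03}. \tag{1}$$

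They are natural for maps of extensions. We call the image of a class its E¹³- or E²²-*component*. One special case of (1) will recur.

**(C)** Let G be perfect with H²(G;𝔽_p) ≅ 𝔽_p, and let p.G be the nonsplit central extension. Inflation embeds H⁴(G), with index at most p, in the group of classes in H⁴(p.G) that vanish on the central ℤ/p. For odd p, every class vanishes on that subgroup [JT2, Lemma 2.4].

For an elementary abelian p-group E, we have H²(E) = E\* and H³(E) = ∧²E\*. For odd p, also H⁴(E) = S²E\* ⊕ ∧³E\*. Now let p be odd and m ≥ 3, and consider the extraspecial group p^{1+2m} of exponent p, with central quotient E and commutator form β. The spectral sequence in [JT2, Lemma 3.3] gives its cohomology:

$$H^2=E^*,\qquad H^3=\wedge^2E^*/\langle\beta\rangle,\qquad H^4=S^2E^*\oplus\wedge^3E^*/(E^*\wedge\beta). \tag{2}$$

Let u be the standard generator of H²(ℤ/n). For n = 3, the class u² is independent of the choice of generator. If ℤ/n acts by rotations through angles 2πmᵢ/n, with Σmᵢ even, then

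$$p_1/2=\tfrac12\left(\sum m_i^2\right)u^2. \tag{3}$$

Finally, H⁴(D₈) ≅ ℤ/4 ⊕ (ℤ/2)² is detected on cyclic subgroups. To see this, restrict c₂ of the plane representation and the squares of the classes in H²(D₈).

### 2.2. Quoted results

Let T̃ be the even part of the Golay cocode. Its nonzero elements are 276 duads and 1771 sextets. Fix two of the 24 points, a and b, and let L = M₂₂:2 be the stabilizer of {a,b}. Put

U = {Golay words disjoint from {a,b}},  T = T̃/⟨ab⟩ ≅ U\*.

These are absolutely irreducible 10-dimensional L-modules, and they are not self-dual.

**(Q1)** The class ω has order 24 [JF, Theorem 1]. Its restriction to a cyclic subgroup is given by the multiplier of the McKay–Thompson series [JF, §2.1]. In particular it is nonzero on the classes 3C, 4B and 4D (see [Lin, Table 1]). The subgroup 2.Fi₂₂ < Fi₂₃ < 3.Fi′₂₄ of 𝕄 meets the class 4B [JT2, proof of Theorem 8.4].

**(Q2)** H⁴(Co₀) ≅ ℤ/24 and H⁴(Co₁) ≅ ℤ/12. Take D₈ < A₆ < A₉ in the subgroup A₉ × S₃ of Co₁. Its preimage in Co₀ is Q₁₆, and H⁴(Co₀)₍₂₎ restricts injectively to it [JT1]. Also H⁴(Co₂) ≅ ℤ/4 [JT2, Theorem 6.3].

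**(Q3)** For the extension 2^{1+24}.Co₁, both E²² and E¹³ have order 2. The first fact is due to Holt [Iv, Lemma 1.8.8], and the second is from [JF, §3.5]. Both are recorded in [JT2, §8.4].

**(Q4)** Hⁱ(L;T) = 0 for i ≤ 2. The groups H¹(L;∧²T) and (∧³T)^L have order 2. Also Hⁱ(M₂₂;∧²U) = 0 for i ≤ 1, and H⁴(T) has no nonzero M₂₂-invariants. See the proofs of [JT2, Theorems 6.3 and 8.4].

**(Q5)** H⁴(M₂₄) ≅ ℤ/12 and H⁴(M₂₃) = 0 [DE]. For the extension 2¹¹.M₂₄ < Fi′₂₄, one has E⁰⁴ = E²² = 0 and |E¹³| = 2. Further, H⁴(Fi₂₂) = 0 and H⁴(3.Fi₂₂) ≅ ℤ/3, and the prime-to-3 part of H⁴(Fi₂₃) is ℤ/2 [JT2, §8.3].

**(Q6)** The groups H⁴(Suz)₍₃₎ and H⁴(Ω₇(3))₍₃₎ vanish. For p ≥ 5, the p-parts of H⁴(𝕄), H⁴(Fi′₂₄) and H⁴(HN) vanish [JT2, Lemma 4.4 and Theorems 6.8, 8.2, 8.4, 8.6].

## 3. Restriction to involutions

For ξ ∈ H⁴(G) and an involution g, write ξ(g) ∈ 𝔽₂ for the restriction of ξ to ⟨g⟩, and put ξ(1) = 0. The following lemma, and the idea of applying it to sporadic groups, are due to Mason [Ma].

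**Lemma 3.1.** Let E be an elementary abelian 2-group. Sending ξ to the function g ↦ ξ(g) identifies H⁴(E) with the polynomial functions of degree at most 3 on E that vanish at the origin.

*Proof.* The group H⁴(E) has exponent 2, so it consists of the integral Bocksteins of the cubic forms in H³(E;𝔽₂). The Bockstein of a form goes to the function defined by that form. So the map is onto. If E has rank n, both sides have dimension $n+\binom n2+\binom n3$. ∎

We will use the fact that a function of degree less than n sums to zero over 𝔽₂ⁿ.

**Lemma 3.2.** An M₂₂-invariant class ξ ∈ H⁴(T̃) has ξ(ab) = 0. An M₂₄-invariant class is zero.

*Proof.* Choose i, j, k, l so that the six points a, b, i, j, k, l lie in no octad. Sum ξ over the 4-dimensional space spanned by ab and the even subsets of {i,j,k,l}.

The six terms of type ij cancel, as do the six terms of type abij. By our choice, ijkl and abijkl are both sextets in which a and b lie in different tetrads. Such a sextet is determined by the three other points in the tetrad containing a. Since M₂₂ is 3-transitive, these two terms also cancel. Only ξ(ab) remains, so it is zero.

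An M₂₄-invariant class therefore vanishes on all duads. Summing over T̃ shows that it vanishes on the 1771 sextets as well. ∎

**Lemma 3.3.** Let Q = 2₊^{1+2n} with n ≥ 4. The classes in H⁴(Q) that vanish on all involutions are inflated from V = Q/Z(Q), and they form a group of order at most 2.

*Proof.* Let q be the quadratic form on V, and β its polarization. We first prove:

(∗) If a function f of degree d ≤ 3 vanishes wherever q does, then f = ℓq with deg ℓ ≤ d − 2.

The ring of functions on V, filtered by degree, has associated graded ring ∧V\*. Since (1+q)f = 0, the leading term of f is killed by β. The complex (∧V\*, β∧−) is a tensor product of n complexes, each with cohomology only in degree 1. So it is exact below degree n. We can therefore subtract a multiple of q to lower the degree of f, and (∗) follows by induction.

Now let ξ vanish on all involutions, and filter by Z(Q). Then ξ ∈ F², and its E²²-component is a quadratic form ρ ∈ H²(V;𝔽₂). For a nonzero singular vector v, the preimage of ⟨v⟩ is a four-group, on which ξ vanishes by Lemma 3.1. Hence ρ(v) = 0. By (∗), ρ is 0 or q.

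Suppose ρ = q. Choose a subgroup 2₊^{1+6} of Q, and identify it with the preimage in Spin(7) of the diagonal subgroup of SO(7). Let λ be the restriction of p₁/2 to it. By (3), λ vanishes on the centre, has value 1 on every noncentral involution, and is nonzero on every ℤ/4.

Thus λ is inflated on the preimage of each singular line. It is not inflated on the preimage of a nonsingular line, because inflation from ℤ/2 to ℤ/4 is zero on H⁴. So λ also has E²²-component q.

It follows that ξ − λ is inflated from a function f of degree at most 3 on 𝔽₂⁶. This function equals 1 on all 35 nonzero singular vectors. Then (1+q)f has degree at most 5 and nonzero sum over 𝔽₂⁶, a contradiction.

Hence ρ = 0, and ξ is inflated from a function that vanishes on singular vectors. By (∗), that function is (ℓ+ε)q with ℓ linear and ε ∈ 𝔽₂. The class corresponding to ℓq is the Bockstein of ℓ∪q. It inflates to zero, since q is the extension class of Q. So ξ is determined by ε. ∎

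## 4. The Monster

We use Conway's description [Co] (see also [Se]). Let z be a 2B-involution, with centralizer C = Q.Co₁. Here Q = 2₊^{1+24} and Q/⟨z⟩ = Λ/2Λ, where Λ is the Leech lattice. The group C has odd index in 𝕄.

The group Q contains a copy {x_δ} of the cocode, on which the normalizer in C induces M₂₄. The involution x_δ has class 2A when δ is a duad, and class 2B when δ is a sextet.

The representation 𝒢 = 1 ⊕ 196883 restricts to C as

$$S^2(\Lambda_{\mathbb R})\ \oplus\ 98280\ \oplus\ (\Lambda_{\mathbb R}\otimes 4096). \tag{4}$$

The middle summand is monomial, with its lines indexed by the pairs ±v of minimal vectors of Λ.

**Lemma 4.1.** The group C has a subgroup Γ = Y × ⟨s⟩, with z ∈ Y ≅ Q₁₆ and s of order 3, such that:

(a) the map Y → Co₁ lifts to an isomorphism onto the subgroup Q₁₆ < Co₀ of (Q2);

(b) s has class 3C, and the elements of Y of orders 4 and 8 have traces −12 and 0 on 𝒢;

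(c) Y centralizes a 2A-involution;

(d) ω restricts to Y with order 8.

*Proof.* The subgroup A₆ × S₃ of Co₁ commutes with a 3-cycle of A₉. That 3-cycle acts without fixed points on Λ/2Λ, and has centralizer 3.Suz in Co₁. The centralizer in C of a lift of order 3 is the nonsplit double cover 6.Suz (compare [JT2, §8.4]). The preimage of 3.Suz in Co₀ is the same double cover.

In 6.Suz < C, let Y be the preimage of D₈, and let s be the order-3 lift of an element of order 3 in S₃. This gives (a).

The element s acts on Λ with trace 0 and fixed lattice √3E₈, so it fixes no minimal vector. By (4), its trace on 𝒢 is 0, which identifies the class 3C.

An element y ∈ Y∖⟨z⟩ acts on Λ with trace 0 and no eigenvalue ±1. So it has trace 0 on the last two summands of (4). Its trace on the first summand is ½tr(y²|Λ). This proves (b), and shows that the elements of order 4 in Y have class 4D.

The normalizer of ⟨s⟩ in 𝕄 is S₃ × Th, so Y < Th. An involution in the factor S₃ commutes with an element of order 31, so it has class 2A. This proves (c).

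By (Q1), ω is nonzero on a subgroup ℤ/4 of Y. So its restriction is not divisible by 4 in H⁴(Y) ≅ ℤ/16. Since ω has order 24, (d) follows. ∎

**Proposition 4.2.** |H⁴(𝕄)₍₂₎| ≤ 8.

*Proof.* Regard S = H⁴(𝕄)₍₂₎ as a subgroup of H⁴(C), and filter by Q. Both classes of involutions in 𝕄 meet T̃. By Lemma 3.2, every element of S vanishes on all involutions. By Lemma 3.3, the image of S in E⁰⁴ has order at most 2. In view of (1) and (Q3), it is enough to show that S ∩ F⁴ = 0.

Let α be the element of order 2 in H⁴(Co₁)₍₂₎ ≅ ℤ/4. If S ∩ F⁴ ≠ 0, then some ξ ∈ S restricts on C to the inflation of α. By (C) and (Q2), the inflation of α to Co₀ is four times a generator of H⁴(Co₀)₍₂₎ ≅ ℤ/8. This has two consequences.

First, ξ is nonzero on Y, by (Q2) and Lemma 4.1(a).

Second, α vanishes on Co₂, because Co₂ lifts to Co₀ and H⁴(Co₂) has exponent 4. Take a 2A-involution t ∈ Q. Then C_C(t) = 2^{2+22}.Co₂ has image Co₂ in Co₁, so ξ vanishes on C_C(t). This subgroup has odd index in C_𝕄(t) = 2.𝔹, since both orders have 2-part 2⁴².

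Hence ξ vanishes on the centralizer of every 2A-involution. By Lemma 4.1(c) it vanishes on Y, a contradiction. ∎

The next bound is asserted in [JT2]. The argument there is phrased using a splitting of ∧²E\* that is unavailable when p divides m, as it does for 3^{1+12}. We give an independent proof.

**Proposition 4.3.** |H⁴(𝕄)₍₃₎| ≤ 3.

*Proof.* The subgroup 3^{1+12}.2Suz contains a Sylow 3-subgroup. The group 2.Suz acts on E = 𝔽₃¹² symplectically and absolutely irreducibly, and it contains −1. So (2) gives E⁰⁴ = E²² = 0. The inflated 3-part vanishes by (Q6). It remains to show that dim H¹(Suz;M) ≤ 1 for M = ∧²E\*/⟨β⟩.

The module E is the complex Leech lattice modulo √−3. We use two maximal subgroups of Suz [W1].

*The involution centralizer P₁ = 2^{1+6}.Ω₅(3).* Its preimage in 2.Suz preserves a decomposition E = E₄ ⊥ E₈. It induces Sp₄(3) on E₄, and the kernel 2^{1+6} of this action is absolutely irreducible on E₈. So the O₂(P₁)-invariants of M are ∧²E₄\* = 𝔽₃ ⊕ 𝔽₃⁵. Therefore

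dim M^{P₁} = 1  and  H¹(P₁;M) = H¹(Ω₅(3);𝔽₃⁵).

The last group has dimension at most 1. Indeed, the normal subgroup 3^{1+2}:Q₈ of the parabolic 3^{1+2}:SL₂(3) has no invariants on 𝔽₃⁵, so restriction to it is injective on H¹. For this subgroup the composition factors have dimensions 2, 1, 2, and their first cohomology groups have dimensions 1, 0, 1. The connecting map from H⁰ of the middle factor removes one dimension.

*The four-group normalizer P₂ = 2^{2+8}:(A₅×S₃).* Its preimage permutes three mutually orthogonal 4-spaces, one of which is E₄, with stabilizer P₁∩P₂. The preimage of O₂(P₂) induces the absolutely irreducible group 2₋^{1+4} on each of them. So the O₂(P₂)-invariants of M are 𝔽₃³/⟨(1,1,1)⟩, on which S₃ permutes coordinates and A₅ acts trivially. Since 𝔽₃³ is projective for S₃,

dim M^{P₁∩P₂} = 1  and  H¹(P₂;M) ≅ H²(S₃;𝔽₃) = 0.

Take a class in H¹(Suz;M) that vanishes on P₁, and view it as an affine action on M. The fixed sets of P₁ and P₁∩P₂ are both affine lines, so they coincide. The group P₂ has a fixed point, which lies on this line. That point is fixed by ⟨P₁,P₂⟩ = Suz, so the class is zero. Thus H¹(Suz;M) embeds in H¹(P₁;M). ∎

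Propositions 4.2 and 4.3, together with (Q1) and (Q6), prove **Theorem A(1)**.

**Proof of Theorem B.** By Lemma 4.1 and (Q1), restriction H⁴(𝕄) → H⁴(Γ) is injective. Dually, H₃(Γ) → H₃(𝕄) is onto. The group Γ < U(2) acts freely on S³, and the fundamental class of S³/Γ generates H₃(Γ). This proves (1).

Johnson-Freyd showed in [JF, §3.4] that Theorem A(1) implies (2).

For (3), it suffices to show that p₁/2(𝒢) vanishes on ⟨s⟩ and has order 2 on Y. On ⟨s⟩, the representation 𝒢 is 65628 copies of the regular representation, and 3 divides 65628.

On Y, split 𝒢 into the eigenspaces 𝒢⁺ and 𝒢⁻ of z. The character of 𝒢⁻ = Λ_ℝ ⊗ 4096 vanishes outside ⟨z⟩. So 𝒢⁻ is 12288 copies of an 8-dimensional spin representation, and it contributes zero in ℤ/16.

The space 𝒢⁺ is a representation of D₈ = Y/⟨z⟩ of dimension 98580. It has trace −12 on involutions and trace 0 on elements of order 4. Each involution has a (−1)-eigenspace of dimension 49296, a multiple of 8. Involutions detect H¹ and H² of D₈ with 𝔽₂-coefficients, so 𝒢⁺ is spin on D₈. By (3), its class p₁/2 vanishes on involutions. On ℤ/4 it equals

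½(24648·1² + 12321·2²)u² = 2u².

Hence p₁/2(𝒢⁺) = 2c₂(Π), where Π is the plane representation of D₈.

Let Δ be a faithful 2-dimensional representation of Y, so that c₂(Δ) generates ℤ/16. We have S²Δ = Π ⊕ det Π and c₂(S²Δ) = 4c₂(Δ). So 2c₂(Π) inflates to 8c₂(Δ), which has order 2. ∎

## 5. The Fischer groups

The local subgroups used here are described in [ATLAS], [RS] and [W2].

**Proposition 5.1.** H⁴(2.Fi₂₂) ≅ ℤ/2, generated by ω, and H⁴(6.Fi₂₂) ≅ ℤ/6.

*Proof.* The group 2.Fi₂₂ contains T̃.M₂₂, and its central involution is ab. By Lemma 3.2, every class vanishes on the centre. By (C) and (Q5), |H⁴(2.Fi₂₂)| ≤ 2. By (Q1), ω restricts nontrivially. The second statement now follows from (Q5). ∎

**Proposition 5.2.** H⁴(Fi₂₃) ≅ ℤ/2, generated by ω.

*Proof.* By (Q1) and (Q5), it suffices to show that the 3-part vanishes. We work at the prime 3. The subgroup O:S₃, with O = PΩ₈⁺(3), has index prime to 3.

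Consider the parabolic of O with unipotent radical 3^{1+8}. Its Levi subgroup contains three commuting copies of SL₂(3), one for each outer node of D₄. Let R be the product of their quaternion subgroups, and let X ≅ 3³ be the product of their positive root subgroups. Then (3^{1+8}R):X contains a Sylow 3-subgroup of O.

The group R is absolutely irreducible and symplectic on 𝔽₃²⊗𝔽₃²⊗𝔽₃², and it contains −1. By (2), Hʲ(3^{1+8}R)₍₃₎ = 0 for 1 ≤ j ≤ 4. So any class on O restricts on (3^{1+8}R):X to a class inflated from X. Such a class vanishes on 3^{1+8} and is detected on X. But the reflection in the central simple root conjugates X into 3^{1+8}. Hence H⁴(O)₍₃₎ = 0.

The group O is perfect and its Schur multiplier is a 2-group. So any ξ ∈ H⁴(Fi₂₃)₍₃₎ restricts on O:S₃ to a class inflated from S₃.

The group O:S₃ is generated by Fischer transpositions, which map to transpositions of S₃. Two with different images have a product of order 3 outside O, and this product detects ξ. Two noncommuting O-conjugate transpositions have a product of order 3 inside O, where ξ vanishes. All products of two noncommuting transpositions are conjugate in Fi₂₃. So ξ = 0. ∎

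**Proposition 5.3.** |H⁴(Fi′₂₄)₍₂₎| ≤ 2.

*Proof.* The subgroup 2¹¹.M₂₄ has odd index. Let μ generate H⁴(M₂₄)₍₂₎ ≅ ℤ/4. By (Q5), it suffices to show that the inflation of 2μ does not extend to Fi′₂₄.

Restrict to the octad stabilizer X:A₈, with X = 2⁴, and filter by X. The 15 involutions of X are conjugate, so μ vanishes on X by Lemma 3.1. Since E¹³ has exponent 2, we get 2μ ∈ F².

The class 2μ is nonzero on X:A₈, which has odd index in M₂₄. It vanishes on the complement A₈ < M₂₃. So it is not in F⁴, and its E²²-component is represented by a nonzero element y ∈ H²(A₈;X\*).

The corresponding 2-local subgroup of Fi′₂₄ is P.(S₃×A₈), with P special of shape 2^{6+8}. Its centre Z is the irreducible 6-dimensional A₈-module, centralized by S₃. The quotient P/Z is W⊗X, where W is the 2-dimensional irreducible S₃-module. The subgroup P.A₈ lies in 2¹¹.M₂₄ and maps onto X:A₈, with P mapping onto X.

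Filter H⁴(P.A₈) by P. An element τ of order 3 lifting a 3-cycle of S₃ acts on this spectral sequence. It has no nonzero fixed points on E²² = H²(A₈;(W⊗X)\*).

On the other hand, τ acts trivially on E⁰³ = H³(P)^{A₈}. Indeed, the spectral sequence for Z < P shows that [H³(P),τ] is built from a quotient of W⊗∧²X\* and a submodule of W⊗X\*⊗Z\*. Neither has nonzero A₈-invariants. It follows that d₂: E⁰³ → E²² is zero.

The map X\* → (W⊗X)\* is a split injection of A₈-modules. So the inflation of 2μ to P.A₈ has nonzero E²²-component, namely the image of y. It is therefore not τ-invariant, and it cannot extend to Fi′₂₄. ∎

For the prime 3 we need a lemma on Ω = Ω₇(3) and its natural module V.

**Lemma 5.4.**

(a) (∧³V)^Ω = 0 and H¹(Ω;∧²V) = 0.

(b) There are a nonsingular vector v and a subgroup J ≅ 3² of Ω fixing v with the following properties. The involution ι that fixes v and negates v^⊥ lies in Ω. Under restriction to J and orthogonal projection V → ⟨v⟩, every nonzero class in H²(Ω;V) maps to a nonzero element of ∧²J\* ⊂ H²(J;𝔽₃).

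*Proof.* (a) Choose an orthonormal basis. The diagonal subgroup 2⁶ has no invariants on ∧²V or ∧³V. Its normalizer 2⁶:A₇ is maximal in Ω.

Splitting the basis as 4+3 gives a subgroup Ω₄⁺(3)×Ω₃(3), which is not monomial. Its normal subgroup 2^{1+4}×2² is monomial and has no invariants on ∧²V.

In any affine action of Ω on ∧²V, each of these two 2-groups has a unique fixed point. Together they generate a 2-group, so the two points coincide. This point is fixed by both normalizers, hence by Ω.

(b) Write V = I ⊕ X ⊕ I\*, with I a totally singular plane. The stabilizer of I contains P = R_u:(SL₂(3)×A₄), which has index prime to 3 in Ω. Here R_u = 3^{1+6}, with abelianization E = I⊗X.

Put R = Q₈×2² < SL₂(3)×A₄. Choose an orthogonal basis v₁, v₂, v₃ of X that diagonalizes 2² and is permuted cyclically by an element of A₄. By (2), the groups Hʲ(R_u;𝔽₃) for j = 0, 1, 2 are

𝔽₃,  E\*,  E\* ⊕ ∧²E\*/⟨β⟩.

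The last summand is spanned by cup products.

After tensoring with I or I\*, none of these has R-invariants: use 2² on the terms involving E\* itself, and −1 ∈ Q₈ on the others. It follows that

H²(Ω;V) ↪ H²(P;V/I) ≅ H²(P;X).

After tensoring with X, there are R-invariants only for j = 2. Since (∧²E\*)^{Q₈} = S²X\*, they have the basis

v₂\*v₃\*⊗v₁,  v₃\*v₁\*⊗v₂,  v₁\*v₂\*⊗v₃.

So H²(P;X) restricts injectively to R_u, with image in the line spanned by the sum of these three elements.

Let e, e′ be a basis of I. Take v = v₁, and let J be generated by the Eichler transformations for e⊗v₂ and e′⊗v₃. They commute and fix v₁. The alternating form on E corresponding to v₂\*v₃\* is nonzero on this pair. Finally, ι ∈ R. ∎

**Proposition 5.5.** H⁴(Fi′₂₄)₍₃₎ = 0.

*Proof.* Let ξ be a class in this group. On each subgroup of order 3 it has a value in 𝔽₃, the coefficient of u². We will use that H⁴(3²) consists of quadratic forms, and that the values of a quadratic form on the four lines of 𝔽₃² sum to zero.

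There are five classes of elements of order 3. The classes 3A to 3D meet Fi₂₃, so ξ vanishes on them by Proposition 5.2. The normal subgroup 3² of (3²:2×G₂(3)).2 has two lines of class 3A and two of class 3E. So ξ also vanishes on 3E.

Restrict ξ to the nonsplit extension V·Ω = 3⁷·Ω₇(3), which contains a Sylow 3-subgroup. The restriction to V has zero ∧³-part by Lemma 5.4(a), and zero S²-part by the previous paragraph. By Lemma 5.4(a) again, ξ ∈ F². If its E²²-component vanishes, then ξ = 0 by (Q6). Suppose that it does not vanish.

Lift ι to an involution, and let H be the centralizer of this involution in V.J. Then H is a central extension of J by ⟨v⟩. We apply Lemma 5.4(b) twice. Applied to the extension class of V·Ω, it shows that H = 3₊^{1+2}. Applied to ξ, it shows that the restriction of ξ to H, filtered by the centre, has as its E²²-component a generator of ∧²J\*.

Let c be the second Chern class of a faithful 3-dimensional representation of H. It vanishes on the centre and has value −1 on every other subgroup of order 3. Its values on the four classes of noncentral subgroups of order 3 have nonzero sum, so c is not inflated from J. It is invariant under an automorphism that fixes the centre and inverts J. So its E²²-component also generates ∧²J\*.

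Thus ξ restricts on H to ±c plus an inflated class. Its four values then have nonzero sum. This contradicts the vanishing of ξ on all subgroups of order 3. ∎

By (C), |H⁴(3.Fi′₂₄)₍₃₎| ≤ 3. The centralizer 3×Th of a 3C-element of 𝕄 contains 3A-elements. So the 3A-centralizer 3.Fi′₂₄ contains 3C-elements. By (Q1), the restriction of ω to 3.Fi′₂₄ has order divisible by 6. Together with Propositions 5.3 and 5.5 and (Q6), this gives

H⁴(3.Fi′₂₄) = ⟨ω⟩ ≅ ℤ/6  and  H⁴(Fi′₂₄) ≅ ℤ/2.

## 6. The Baby Monster

The odd part of H⁴(𝔹) vanishes. A Sylow 3-subgroup lies in Fi₂₃, so Proposition 5.2 applies. A Sylow 5-subgroup lies in HN, so (Q6) applies. For p ≥ 7, a Sylow subgroup is elementary abelian of rank at most 2, and there are fewer than (p−1)/2 classes of elements of order p. The p-part then vanishes by [JT2, Lemma 2.2].

From now on we consider only 2-parts. The main task is the following bound.

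**Proposition 6.1.** |H⁴(𝔹)| ≤ 4.

### 6.1. The four-group normalizer

Conway's subgroup 2^{2+11+22}.(M₂₄×S₃) of 𝕄 normalizes a four-group W = {1,w₁,w₂,w₃} < Q, with w₁ = z [Co, Se]. It is generated by:

- elements x_d and y_d, indexed by lifts of Golay words to the Parker loop;
- the group 2¹².M₂₄ of standard automorphisms of that loop, which contains the cocode {x_δ};
- a triality element τ of order 3, which permutes the wᵢ cyclically.

Even standard automorphisms centralize τ, and odd ones invert it. We have x_d², y_d² ∈ W and, for even δ,

$$[x_d,x_\delta]=w_1^{|d\cap\delta|},\qquad [y_d,x_\delta]=w_2^{|d\cap\delta|},\qquad [x_d,y_e]\in x_{d\cap e}W. \tag{5}$$

Put t = x_{ab}, so that 𝔹 = C_𝕄(t)/⟨t⟩. The centralizer of t in Conway's subgroup, taken modulo t, is

N = 2^{2+10+20}.(L×S₃).

It has odd index in 𝔹. It has normal subgroups W < A < P = O₂(N), where

A = W×T is elementary abelian,  [A,P] = W,  P̄ := P/A ≅ W⊗U.

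The element x_d y_e maps to w₁⊗d + w₂⊗e in P̄. The factor L acts trivially on W, and the factor S₃ acts trivially on A/W = T.

Put N̄ = N/A and D = N_N(⟨τ⟩) = T.(L×S₃). Then D/T is a complement to P̄ in N̄. Also D splits over T, because Hⁱ(L;T) = 0 for i ≤ 2.

Fix two involutions of D. The first is r = x_a, which maps to a transposition in S₃. The second is an involution g in the factor L of a complement, chosen to interchange a and b and to fix some point i. The images of r and g generate the abelianizations of both D and N̄.

We need three facts about P̄.

**Lemma 6.2.**

(a) H²(P̄;𝔽₂) has no nonzero L-invariants, and H²(P̄;𝔽₂)⊗U has no nonzero (L×S₃)-invariants.

(b) |H¹(L×S₃;∧²P̄\*)| ≤ 2.

(c) The only nonzero (L×S₃)-invariant class in H⁴(P̄) corresponds to the function

φ(w₁⊗d + w₂⊗e) = |d∩e|/2 mod 2.

*Proof.* Over 𝔽₄, the module P̄\* is the sum of two copies of T, namely the two eigenspaces of τ. Evaluating alternating forms on pairs (w₁⊗d, w₂⊗e) identifies (∧²P̄\*)^τ with T⊗T, the space of bilinear forms on U. The transposition (w₁ w₂) acts by transposing forms.

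(a) The module H²(P̄;𝔽₂) has submodule P̄\* and quotient ∧²P̄\*. As an L-module it is therefore filtered by copies of T, ∧²T and T⊗T. None of these has invariants, since T is irreducible and not self-dual.

Its τ-invariants are T⊗T. So for the second statement we must exclude a nonzero invariant product U⊗U → U. The j-th coordinate of such a product is a bilinear form invariant under the stabilizer L₃(4) of j in M₂₂. The composition factors of U for this stabilizer are the trivial module and a 9-dimensional module that is not self-dual. So the only nonzero invariant form is (d,e) ↦ d_j e_j. By transitivity the product would be d∩e, which is not always a Golay word.

(b) Let Sym ⊂ T⊗T be the symmetric forms. There is an exact sequence 0 → ∧²T → Sym → T → 0, so |H¹(L;Sym)| ≤ 2 by (Q4). For the transposition action, H¹(ℤ/2;T⊗T) ≅ T, which has no L-invariants. Now apply inflation–restriction.

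(c) The function φ equals |d|/4 + |e|/4 + |d+e|/4 mod 2. So it is invariant, and it has degree at most 3 because |d|/4 is cubic on the Golay code.

There are no invariants in P̄\* or ∧²P̄\*. Over 𝔽₄, the τ-invariants of ∧³P̄\* are two copies of ∧³T, interchanged by a transposition. By (Q4), the invariants of ∧³P̄\* have dimension 1. Now apply Lemma 3.1. ∎

### 6.2. Proof of Proposition 6.1

The Baby Monster has four classes of involutions. The elements ai, ij and aijk of T lie in three different classes, since their pairs of lifts to 𝕄 have types (2A,2A), (2A,2B) and (2B,2B). By (Q4), every class in H⁴(𝔹) vanishes on T. So the subgroup

K = {ξ ∈ H⁴(𝔹) : ξ vanishes on all involutions}

has index at most 2. We show that |K| ≤ 2. Let ξ ∈ K. By Lemma 3.1, ξ vanishes on every elementary abelian 2-subgroup.

**Step 1: ξ vanishes on D.**

The element τ commutes with an element of order 11, so G₀ = N_𝔹(⟨τ⟩) is S₃ × Fi₂₂:2. Its derived subgroup G₀′ = 3×Fi₂₂ has quotient 2². At the prime 2, the groups H², H³ and H⁴ of G₀′ are 0, ℤ/2 and 0. Hence

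|H⁴(G₀)| ≤ |H¹(2²;𝔽₂)|·|H⁴(2²)| = 32.

The subgroup D has odd index in G₀, so r and g generate G₀/G₀′. Put h = x_{ai} ∈ T < G₀′. In 2.𝔹, conjugation by a lift of g multiplies each of x_a and x_{ai} by t, while x_a and x_{ai} commute. So ⟨r,g,h⟩ is an elementary abelian subgroup of 𝔹 of order 8.

Let ρ, γ, η be the coordinates dual to r, g, h. The first two extend to characters of G₀. The extension class κ ∈ H²(G₀;𝔽₂) of 2.𝔹 restricts to γη plus a form in ρ and γ.

By Lemma 3.1, the Bocksteins of the five classes

ρ³,  γ³,  ρ²γ,  γκ,  ρκ

are therefore linearly independent on ⟨r,g,h⟩. So restriction from H⁴(G₀) to this elementary abelian subgroup is injective. Hence ξ vanishes on G₀, and so on D.

**Step 2: the restriction of ξ to N lies in F² for the filtration by A.**

It lies in F¹, since A is elementary abelian. Let θ ∈ H¹(N̄;∧²A\*) be its E¹³-component. Restricting alternating forms to W gives exact sequences

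0 → M → ∧²A\* → 𝔽₂ → 0,  0 → ∧²U → M → W⊗U → 0.

The group P̄ acts trivially on ∧²U and on W⊗U. By inflation–restriction, (Q4) and the action of τ, we have

H¹(N̄;∧²U) = 0  and  H¹(N̄;W⊗U) ↪ End_{L×S₃}(W⊗U) = 𝔽₂.

So |H¹(N̄;M)| ≤ 2.

No invariant alternating form on A is nonzero on W. Otherwise W^⊥ would be an invariant complement to W, contradicting [A,P] = W. So the connecting map 𝔽₂ → H¹(N̄;M) is injective, hence onto. It follows that

H¹(N̄;∧²A\*) ↪ H¹(N̄;H³(W)) = Hom(N̄,𝔽₂).

Let χ be the image of θ. The class ξ vanishes on the elementary abelian group W⟨g⟩, so χ(g) = 0 by naturality.

The group W⟨r⟩ ≅ D₈ lies in C_Q(t)/⟨t⟩ = 2₊^{1+22}. By Lemma 3.3, the restriction of ξ to this extraspecial group is inflated from its central quotient. So ξ vanishes on all its cyclic subgroups, and hence on W⟨r⟩. This gives χ(r) = 0. Thus χ = 0 and θ = 0.

**Step 3: the restriction of ξ to N is inflated from N̄.**

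Consider the sequence 0 → U → A\* → W\* → 0, and use the spectral sequence of N̄ = P̄:(L×S₃) for its outer terms.

The three terms contributing to H²(N̄;W\*) all vanish:

- H²(L×S₃;W\*) = 0, by the action of τ.
- H¹(L×S₃;P̄\*⊗W\*) = H¹(L;T) = 0, since W is projective and absolutely irreducible for S₃.
- H²(P̄;𝔽₂)⊗W\* has no invariants, by Lemma 6.2(a).

So H²(N̄;U) → H²(N̄;A\*) is onto.

For H²(N̄;U), the middle term vanishes by the action of τ, and the top term vanishes by Lemma 6.2(a). So H²(N̄;U) restricts isomorphically to the complement D/T.

It follows that the inclusion of extensions (D,T) → (N,A) induces an injection

H²(N̄;A\*) → H²(D/T;T\*).

In the spectral sequence for D, the term E⁰³ = (∧²U)^{L×S₃} is zero. By Step 1, any representative of the E²²-component of ξ therefore maps to zero under this injection. Hence ξ restricts on N to the inflation of some ξ̄ ∈ H⁴(N̄).

**Step 4: there are at most two possibilities for ξ̄.**

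Since D splits over T, Step 1 shows that ξ̄ vanishes on the complement D/T. We claim that it also vanishes on P̄. By Lemma 6.2(c), it is enough to find an involution in P on whose image φ equals 1.

Choose an octad O containing a and b, and put H = O∖{a,b}. The Golay code projects onto the even subsets of O, so some word d has d∩O = H. Let e be the sum of d and the complement of O. Then d, e ∈ U and d∩e = H. Thus φ equals 1 on the image of x_d y_e.

In the cocode H = ab. So by (5), the square of x_d y_e lies in W modulo t. Multiplying x_d y_e by x_δ changes its square by $w_1^{|d\cap\delta|}w_2^{|e\cap\delta|}$. Since d and e are independent in U = T\*, a suitable δ makes the square trivial. This proves the claim.

Now filter H⁴(N̄) by P̄. We have E²² = 0, by the action of τ. So the classes that vanish on both P̄ and the complement embed in E¹³. That group has order at most 2, by Lemma 6.2(b).

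Since N has odd index in 𝔹, we conclude that |K| ≤ 2. ∎

### 6.3. Conclusion

The group 2.𝔹 contains T̃.M₂₂, and its central involution is t = x_{ab}. By Lemma 3.2, every class in H⁴(2.𝔹) vanishes on the centre. By Lemma 4.1(c) and (d), the restriction of ω to 2.𝔹 has order at least 8. Therefore (C) and Proposition 6.1 give

8 ≤ |H⁴(2.𝔹)| ≤ 2·|H⁴(𝔹)| ≤ 8.

So H⁴(2.𝔹) ≅ ℤ/8, generated by ω, and H⁴(𝔹) is its subgroup of order 4. This completes the proof of Theorem A. ∎
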